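\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{convention*}{Convention}
\newtheorem*{remark*}{Remark}
\newtheorem*{outl}{Outline}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Hb}{\mathrm{H}_{\mathrm{b}}}
\newcommand{\rHb}{\overline{\mathrm{H}}_{\mathrm{b}}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Diff}{\mathrm{Diff}}
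\newcommand{\Mod}{\mathrm{Mod}}

\begin{document}

\title{The bounded cohomology of transformation groups of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a closed oriented surface of positive genus and let $G$ be the identity component of its group of homeomorphisms, or of $C^r$-diffeomorphisms. We prove that the bounded cohomology of $G$ has the dimension of the continuum in every degree $n\geq2$, even modulo classes of zero seminorm. For $n\geq3$, it contains the bounded cohomology of every finitely generated group as a retract. We also prove that for every closed oriented surface, including the sphere, the diffeomorphism and homeomorphism groups have the same bounded cohomology. It follows that no non-zero cohomology class of positive degree on the identity component is bounded, in any regularity.
\end{abstract}

\section{Introduction}

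\subsection{Closed surfaces vs.\ bounded acyclicity}

Let $S$ be a closed oriented surface of genus at least two. Its group $\Homeo_\circ(S)$ of homeomorphisms isotopic to the identity is contractible \cite{Ham}. By Thurston's theorem \cite{Th,McD}, the underlying abstract group is therefore acyclic. The cohomology of the abstract group $\Diff^\infty_\circ(S)$ is much larger and mostly unknown, since it involves the secondary invariants of foliations.

The \emph{bounded} cohomology of a transformation group has turned out to be small in the cases where it has been fully computed. It vanishes for compactly supported homeomorphisms of $\R^n$, by Matsumoto--Morita \cite{MM}. Monod--Nariman \cite{MN} showed that it is generated by the Euler class for the circle and the $2$-disc. Fournier-Facio--Monod--Nariman \cite{FMN} proved that it vanishes for the full homeomorphism and diffeomorphism groups of $\R^n$, and Zhou \cite{Zh} did so for diffeomorphisms of $S^n$, $n\geq4$.

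Closed surfaces behave differently. Bowden--Hensel--Webb \cite{BHW} discovered that $\Hb^2(\Diff^\infty_\circ(S))$ is infinite-dimensional in positive genus. To our knowledge, no non-zero class was known in any higher degree. Our first result covers all degrees.

\begin{convention*}
Surfaces are closed, connected and oriented. Groups are discrete and coefficients are real. The regularity $r$ ranges over $\{0,1,2,\dots,\infty\}$, with $\Diff^0=\Homeo$. The Banach space $\rHb^n$ is the quotient of $\Hb^n$ by the classes of zero seminorm. A seminormed space $V$ is a \emph{retract} of $W$ if the identity of $V$ factors through $W$ by bounded linear maps.
\end{convention*}

\begin{thmA}[Section \ref{ss:conclusion}]\label{A}
Let $S$ be a surface of positive genus and let $G=\Diff^r_\circ(S)$.
\begin{enumerate}
\item For every $n\geq2$, both $\Hb^n(G)$ and $\rHb^n(G)$ have dimension exactly $2^{\aleph_0}$.
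\item For every $n\geq3$ and every finitely generated group $Q$, the space $\Hb^n(Q)$ is a retract of $\Hb^n(G)$.
\end{enumerate}
\end{thmA}

For \emph{area-preserving} groups, higher classes were constructed by Brandenbursky--Marcinkowski \cite{BM}, and recently in all degrees by Brandenbursky \cite{Br}. Such classes are obtained by integrating against the invariant measure, which the groups of Theorem \ref{A} do not have. Frigerio--Pozzetti--Sisto \cite{FPS}, following Hull--Osin \cite{HO}, extend higher classes from hyperbolically embedded subgroups. That method does not apply either, because $\Diff^\infty_\circ(S)$ is simple and hence not acylindrically hyperbolic.

\subsection{Reading along geodesics: a sketch}

The quasimorphisms of \cite{BHW} come from an action on a hyperbolic graph, through a criterion of Bestvina--Fujiwara \cite{BF}. We show that the same hypothesis is enough in all degrees, with no properness assumption (Theorem \ref{criterion}).

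We encode the generators of $Q$ by long paths in the graph. A geodesic then contains strings of consecutive code paths, and each string spells an element of $Q$. We would like to sum over these strings, as \cite{HO,FPS} sum over cosets.

The difficulty is that translates of a code path can follow a geodesic to any degree of accuracy, so a threshold must decide which ones count. Two sides of a triangle may then disagree at arbitrarily many places along their common leg. We measure accuracy with a visual metric and choose the threshold at random. The probability of a disagreement decays exponentially with the distance to the centre of the triangle, so the expected number of disagreements is bounded. (Exponential decay plays a similar role in Mineyev's straightening \cite{Mi}.) This yields a bounded chain map from $G$ to $Q$.

Finally, $G$ need not contain a copy of $Q$ on which to test the resulting classes. We test them on a free semigroup, using means.

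\subsection{Beyond a fixed regularity}

The upper bound in Theorem \ref{A} comes from a countable combinatorial model for the bounded cohomology. This model is the same in all regularities, and it exists for the sphere as well.

\begin{thmA}[Theorem \ref{regularity}]\label{B}
For every surface $S$ and every $r$, the inclusions $\Diff^r_\circ(S)\to\Homeo_\circ(S)$ and $\Diff^r_+(S)\to\Homeo_+(S)$ induce isomorphisms in bounded cohomology in all degrees.
\end{thmA}

The closest earlier results are the analogous statements for the circle and the $2$-disc \cite{MN}, and the extension of homogeneous quasimorphisms from $\Diff^\infty_\circ(S)$ to $\Homeo_\circ(S)$ in \cite{BHW}.

\subsection{Unboundedness of characteristic classes}

A cohomology class is \emph{bounded} if it has a bounded representative. For a transformation group, this amounts to a Milnor--Wood inequality for flat bundles. The Euler class of flat circle bundles has no analogue for surfaces.

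\begin{corA}[Section \ref{s:classes}]\label{C}
For every surface $S$ and every $r$, no non-zero class of positive degree in $\HH^*(\Diff^r_\circ(S))$ is bounded. In genus at least two, every bounded class in $\HH^*(\Diff^r_+(S))$ is pulled back from the mapping class group.
\end{corA}

We do not decide whether $\Homeo_+(S^2)$ is boundedly acyclic, which is asked in \cite[\S6.2]{FMN}. Theorem \ref{B} shows that the answer is the same for all $\Diff^r_+(S^2)$.

\begin{outl}
Section \ref{s:criterion} states the criterion and two tools. Section \ref{s:surfaces} proves Theorem \ref{B} and deduces Theorem \ref{A} from the criterion, which is proved in Section \ref{s:proof}. Section \ref{s:classes} treats characteristic classes, and Section \ref{s:further} contains further consequences and questions.
\end{outl}

\section{A criterion for non-vanishing}\label{s:criterion}

Let $G$ act on a Gromov hyperbolic graph $X$. Two loxodromic elements $f,f'$ are \emph{equivalent} if, for some $B$, arbitrarily long segments of a quasi-axis of $f$ have $G$-translates that lie in the $B$-neighbourhood of a quasi-axis of $f'$, with matching orientations. We say that $G$ satisfies the \emph{Bestvina--Fujiwara condition} if it has such an action with two inequivalent loxodromic elements whose fixed sets at infinity are disjoint.

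\begin{theorem}\label{criterion}
Let $G$ satisfy the Bestvina--Fujiwara condition. For every $n\geq3$ and every finitely generated group $Q$, the space $\Hb^n(Q)$ is a retract of $\Hb^n(G)$.
\end{theorem}

The condition will be used in the following form.

\begin{proposition}[{\cite[Proposition 2]{BF}}]\label{bf}
Under the Bestvina--Fujiwara condition, there are loxodromic elements $f_1,f_2,\dots$ such that all the elements $f_i^{\pm1}$ are pairwise inequivalent.
\end{proposition}

\subsection{Actions with compactly supported stabilizers}

The two tools below serve for Theorem \ref{B}. A semisimplicial set is \emph{boundedly acyclic} if its complex of bounded cochains has the cohomology of a point.

\begin{theorem}[Monod--Nariman]\label{mn}
Let $G$ act on a boundedly acyclic semisimplicial set $K_\bullet$. Suppose that every stabilizer is isomorphic to a finite power of the compactly supported group $\Diff^r_c(\R^2)$. Then $\Hb^*(G)\cong\Hb^*(G\backslash K_\bullet)$, naturally in the pair $(G,K_\bullet)$.
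\end{theorem}

This is a case of \cite[Theorem 3.3]{MN}, which asks that the stabilizers be boundedly acyclic with uniformly bounded vanishing moduli. That holds because $\Diff^r_c(\R^2)^{\mathbb N}$ is boundedly acyclic; see \cite[Lemma 2.3 and Proposition 2.6]{MN}. The isomorphism is natural since it comes from the double complex $\ell^\infty(G^{q+1}\times K_p)^G$.

\subsection{Coning after subdivision}

For a simplicial complex $K$, let $K_p$ be the set of $(p+1)$-tuples of vertices that span a simplex, with repetitions allowed. Chains carry the $\ell^1$-norm.

\begin{lemma}\label{cone}
Let $K$ be non-empty. Suppose that for every finite subcomplex $K'$ there are vertices $v_\sigma$ of $K$, indexed by the simplices of $K'$, such that:
\begin{enumerate}
\item all the $v_\sigma$ together span a simplex;
\item for each $\sigma$, the set $\sigma\cup\{v_\tau:\tau\supseteq\sigma\}$ spans a simplex.
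\end{enumerate}
Then $K_\bullet$ is boundedly acyclic.
\end{lemma}

\begin{proof}
Let $z$ be a reduced $p$-cycle, supported in a finite subcomplex $K'$. Barycentric subdivision is a chain map $\mathrm{sd}$ sending an element of $K'_p$ to a signed sum of $(p+1)!$ flags $\sigma_0\subseteq\dots\subseteq\sigma_p$. Pick a vertex $\lambda_\sigma$ in each simplex $\sigma$. Both $\lambda$ and $v$ define chain maps from flags to $K_\bullet$.

The map $\lambda\circ\mathrm{sd}$ sends each tuple to a chain on the same vertices. Inductive coning therefore gives a chain homotopy from it to the identity, whose norm is bounded in terms of the degree. By (2), the prisms
\[\sum_i(-1)^i(\lambda_{\sigma_0},\dots,\lambda_{\sigma_i},v_{\sigma_i},\dots,v_{\sigma_p})\]
give a chain homotopy from $\lambda$ to $v$. By (1), the cycle $v(\mathrm{sd}\,z)$ can be coned off.

So $z$ bounds a chain of norm at most $C_p\|z\|$, where $C_p$ depends only on $p$. By Hahn--Banach, every bounded cocycle of positive degree has a bounded primitive.
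\end{proof}

\section{Transformation groups of surfaces}\label{s:surfaces}

Fix a surface $S$ and a subgroup $\Lambda$ of its mapping class group $\Mod(S)$. Let $G^r$ be the preimage of $\Lambda$ in $\Diff^r_+(S)$. For trivial $\Lambda$ this is $\Diff^r_\circ(S)$.

\begin{theorem}\label{regularity}
Restriction $\Hb^n(G^0)\to\Hb^n(G^r)$ is bijective, with bounded inverse, for all $n$ and $r$. These spaces have dimension at most $2^{\aleph_0}$.
\end{theorem}

We use two classical facts about $2$-manifolds \cite{Hat,Hi,KS}. First, a smooth structure given near a closed subset extends to the whole manifold, compatibly with a given $C^r$-structure if it is compatible where defined. Second, any two smooth structures on $S$ are related by a homeomorphism isotopic to the identity.

\subsection{Nets of fat curves}

The use of germs is borrowed from the fat points, chords and spheres of \cite{MN,FMN}. Our curves have to cross, and we prescribe how they do so.

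\begin{definition}
A \emph{fat curve} is a germ along $\R/\Z\times\{0\}$ of an orientation-preserving $C^r$-embedding $c\colon\R/\Z\times\R\to S$. Its \emph{core} is the image of $\R/\Z\times\{0\}$.

Two fat curves $c,c'$ are \emph{orthogonal} if their cores meet in finitely many points and, at each such point $c(s,0)=c'(s',0)$, the parameters $s,s'$ are rational and the germ of $c^{-1}c'$ is a Euclidean motion with rotation angle $\pm\pi/2$.

A \emph{net} is a finite sequence of pairwise orthogonal fat curves with no point on three cores. It is \emph{filling} if the union of the cores is connected and its complement is a union of open discs.
\end{definition}

Let $K^r$ be the simplicial complex whose vertices are the filling nets, where distinct vertices span a simplex if they intersect pairwise and their concatenation is a net. This concatenation is connected and contains a filling net, so it is filling too.

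The group $G^r$ acts on $K^r_\bullet$. An element fixes a tuple exactly when it is the identity near all the cores. The stabilizer is thus a product of copies of $\Diff^r_c(\R^2)$, one for each complementary disc.

\subsection{General position}

The curves of a finite subcomplex of $K^r$ can intersect wildly, and there may be no filling net orthogonal to all of them. The next lemma is what replaces this.

\begin{lemma}\label{curve}
Let $\mathcal E$ be a finite set of fat curves, and let $\mathcal F\subseteq\mathcal E$ be a subset whose cores have pairwise finite intersections. Every open annulus $A\subset S$ contains a fat curve, essential in $A$, which
\begin{enumerate}
\item meets each core of $\mathcal E$ in a finite set;
\item avoids every isolated intersection point of two cores of $\mathcal E$;
\item is orthogonal to each member of $\mathcal F$.
\end{enumerate}
\end{lemma}

\begin{proof}
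Let $E$ be the union of the cores. For each ordered pair of cores $C,C'$, take the frontier of $C\cap C'$ inside $C$, and let $Z$ be the union of these frontiers. It contains the points in (2). Each frontier is closed and nowhere dense in a circle, so $Z$ is compact and zero-dimensional. Hence $Z$ separates no connected open subset of $S$ \cite[Chapter IV]{HW}, and $A\setminus Z$ contains a loop that is essential in $A$.

Near a point of $E\setminus Z$, all cores through that point coincide. So $E\setminus Z$ is a closed $1$-submanifold of $S\setminus Z$, and each of its components lies in a core. A component lies in at most one core of $\mathcal F$. Assign to each component a fat curve containing it, taken from $\mathcal F$ when possible. These fat curves give charts on disjoint neighbourhoods of the components. Extend the charts to a smooth structure on $S\setminus Z$, compatible with its $C^r$-structure.

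In this structure, choose a smooth simple closed curve in $A\setminus Z$ that is essential in $A$ and transverse to $E$. After a small isotopy, it has the form $c(\{s\}\times(-\eta,\eta))$ near each crossing, where $c$ is the assigned fat curve and $s$ is rational. Parametrize it so that the crossings occur at rational times, with unit speed in these charts. Orthogonality now prescribes a collar near each crossing. Extend these to a collar of the whole curve.
\end{proof}

\begin{proposition}\label{acyclic}
The semisimplicial set $K^r_\bullet$ is boundedly acyclic.
\end{proposition}

\begin{proof}
We verify Lemma \ref{cone} for a finite subcomplex $K'$, building the nets $v_\sigma$ one after another.

To build $v_\sigma$, cover $S$ by finitely many very small round discs. Apply Lemma \ref{curve} in turn to a thin annulus around each of them. At each step, $\mathcal E$ consists of the curves of $K'$ and all curves built so far, and $\mathcal F$ consists of the curves of $\sigma$ and all curves built so far.

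The new curves bound discs whose interiors cover $S$. Discard any disc contained in another. Since the discs are small, two of them that meet have intersecting boundaries. The union of the boundaries is therefore connected. Each complementary component lies in one of the discs, so it is itself a disc. This defines a filling net $v_\sigma$. If the discs are smaller than every curve of $K'$ and of the earlier nets, then $v_\sigma$ meets all these curves.

All new curves are pairwise orthogonal, and those of $v_\tau$ are orthogonal to those of $\sigma$ whenever $\sigma\subseteq\tau$. Item (2) of Lemma \ref{curve} excludes triple points. Both conditions of Lemma \ref{cone} follow.
\end{proof}

\subsection{The orbit complex}

\begin{lemma}\label{orbits}
The map $G^r\backslash K^r_p\to G^0\backslash K^0_p$ is a bijection of countable sets.
\end{lemma}

\begin{proof}
The fat curves of a $C^0$-net are charts with smooth transition maps near the union of the cores. Extend them to a smooth structure on $S$. A homeomorphism isotopic to the identity carries this structure to the standard one, and so carries the net to a smooth net. This proves surjectivity.

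Suppose that $h\in G^0$ carries one filling $C^r$-net to another. Then $h$ is a $C^r$-diffeomorphism near the cores. The complement of a small regular neighbourhood of the cores is a union of closed discs, and the germ of $h$ along the boundary of each disc extends to a $C^r$-diffeomorphism onto the image disc. The resulting diffeomorphism is isotopic to $h$ by the Alexander trick, so it lies in $G^r$. This proves injectivity.

For each pair of curves in a net, list the parameters and signs of their crossings. There are countably many possible lists. If two filling nets $(c_i)$ and $(c_i')$ have the same lists, then the germs $c_i'c_i^{-1}$ glue, and extend over the complementary discs to an element of $\Homeo_+(S)$. Since $G^0$ has countable index in that group, there are countably many orbits.
\end{proof}

\subsection{Verifying the criterion}\label{ss:conclusion}

\begin{proof}[Proof of Theorems \ref{regularity} and \ref{B}]
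By Proposition \ref{acyclic} and Theorem \ref{mn}, restriction is identified with the map $\Hb^n(G^0\backslash K^0_\bullet)\to\Hb^n(G^r\backslash K^r_\bullet)$. By Lemma \ref{orbits} this map is bijective, and both sides are subquotients of $\ell^\infty(\mathbb N)$. Restriction is induced by a bounded map of Banach complexes, so its inverse is bounded by the open mapping theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{regularity}, we may take $r=\infty$, and the upper bounds hold. Bowden--Hensel--Webb prove that the fine curve graph of $S$ is hyperbolic, and that the action of $\Diff^\infty_\circ(S)$ on it satisfies the Bestvina--Fujiwara condition \cite{BHW}. So (2) follows from Theorem \ref{criterion}.

Let $n\geq3$, and let $Q$ be the free product of $k$ fundamental groups of closed oriented hyperbolic $n$-manifolds. The $k$ volume classes are bounded \cite{Gr} and dual to the fundamental cycles, so $\dim\rHb^n(Q)\geq k$. By (2), the Banach space $\rHb^n(G)$ is infinite-dimensional. The same holds for $n=2$ by \cite{BHW}, since $\rHb^2=\Hb^2$ \cite{MM}. An infinite-dimensional Banach space has dimension at least $2^{\aleph_0}$.
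\end{proof}

\section{Proof of the criterion}\label{s:proof}

Fix $n\geq3$ and elements $q_1,\dots,q_d$ that generate $Q$ as a semigroup. Put $N=4(n+2)^3+1$. Choose a base point $x_*\in X$ and $Nd+2$ of the elements given by Proposition \ref{bf}.

\begin{convention*}
The parameter $L$ is taken large after all these choices. We write $O(1)$ for a quantity bounded in terms of these choices and of $X$, independently of $L$. Two points are \emph{close} if their distance is $O(1)$. Gromov products are written $(x|y)_o$. We use the Morse lemma, the local-to-global principle for broken geodesics, and tree approximation as in \cite{GH}.
\end{convention*}

\subsection{Markers}

Replace each chosen element by its least positive power that moves $x_*$ by at least $L$. Name the resulting elements
\[u,\quad v,\quad b_{t,i}\qquad(1\leq t\leq N,\ 1\leq i\leq d).\]
For such an element $f$, a \emph{block of type $f$} is a $G$-translate of the oriented geodesic $[x_*,fx_*]$. It has length $L+O(1)$. The Morse lemma and Proposition \ref{bf} give:

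\begin{itemize}
\item[$(*)$] Two blocks can stay close along a length of at most $O(1)$, unless they have the same type and run in the same direction.
\end{itemize}

A positive word in these elements spells a path made of blocks. By $(*)$, the Gromov products at its corners are $O(1)$. So the path stays close to any geodesic joining its endpoints, passing the corners in order. Set
\[g_i=v\,b_{1,i}\cdots b_{N,i}\,u.\]

\begin{definition}
A \emph{marker of type $i$} is a $G$-translate of the path spelled by $u\,g_i\,v$. Its \emph{body} is the part spelled by $g_i$. The initial and terminal points $o,o'$ of the body are its \emph{junctions}. We write $p,p'$ for the initial and terminal points of the whole marker.
\end{definition}

Thus each junction has a $u$-block before it and a $v$-block after it.

For a small $\varepsilon>0$ depending only on $X$, let $\rho_o(x,y)$ be the infimum of $\sum_{j=1}^m e^{-\varepsilon(z_{j-1}|z_j)_o}$ over all sequences $x=z_0,\dots,z_m=y$ with $m\geq1$. This family of functions is $G$-invariant, satisfies the triangle inequality, and obeys
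\begin{equation}\label{visual}
\tfrac12e^{-\varepsilon(x|y)_o}\leq\rho_o(x,y)\leq e^{-\varepsilon(x|y)_o};
\end{equation}
see \cite[\S5]{Va}. For a marker $\mu$, put
\[s(\mu;x,y)=\max\{\rho_o(x,p),\ \rho_{o'}(y,p')\},\qquad\theta_0=e^{-\varepsilon L/2}.\]
We say that $\mu$ \emph{lies forward on} $(x,y)$ if $s(\mu;x,y)<2\theta_0$, and \emph{lies backward on} $(x,y)$ if $s(\mu;y,x)<2\theta_0$. The relevant value of $s$ is its \emph{score}.

If $\mu$ lies forward, then $(x|p)_o$ and $(y|p')_{o'}$ are at least $L/2-O(1)$. Since $(p|o')_o$ and $(o|p')_{o'}$ are $O(1)$, so are $(x|o')_o$ and $(o|y)_{o'}$. Hence $[x,y]$ stays close to the body of $\mu$, and follows $\mu$ for a further length $L/2-O(1)$ beyond each junction.

\begin{lemma}\label{separation}
Consider two markers lying on $(x,y)$.
\begin{enumerate}
\item A junction of one and a junction of the other are either close or at distance at least $L/3$. If they are close, the markers have the same direction.
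\item Either the bodies overlap along $[x,y]$ in length $O(1)$, or the markers have the same type and direction and their corresponding junctions are close.
\end{enumerate}
\end{lemma}

\begin{proof}
Project the blocks to intervals of $[x,y]$ and apply $(*)$. Let two junctions be at distance $D<L/3$. Their adjacent blocks have long overlaps, so the directions agree. The $v$-block after the earlier junction then overlaps the $u$-block before the later one in length $D-O(1)$. So $D=O(1)$, which is (1).

If the bodies have a long overlap, then the directions agree and a junction of one lies in the body of the other. The interior of a body contains no passage from a $u$-block to a $v$-block. So that junction is close to a junction of the other marker, necessarily the corresponding one. Comparing the blocks $b_{t,i}$ shows that the types agree.
\end{proof}

The second alternative in (2) is an equivalence relation. Its classes are the \emph{occurrences} on $(x,y)$. There are finitely many, and they are linearly ordered along $[x,y]$. The score of an occurrence is the infimum of the scores of its markers.

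For each $(g,h)\in G^2$, choose a representative of every occurrence on $(gx_*,hx_*)$. We do this equivariantly, which is possible because $G$ acts freely on $G^2$. The blocks and junctions of an occurrence are those of its representative.

\subsection{Potentials}

Let $\sigma=(h_0,\dots,h_k)\in G^{k+1}$ with $k\leq n+1$. Its \emph{sides} are the pairs $(h_ix_*,h_jx_*)$ with $i<j$. Define a graph $\Gamma(\sigma)$ whose vertices are the junctions of all occurrences on all sides. Each occurrence of type $i$ gives an edge from $o$ to $o'$, labelled $q_i$. Any two vertices at distance at most $L/4$ are joined by an edge labelled $1$.

A \emph{potential} is a map $\ell$ from the vertices to $Q$ such that $\ell(w')=\ell(w)q$ for every edge from $w$ to $w'$ labelled $q$.

\begin{lemma}\label{potential}
The graph $\Gamma(\sigma)$ has a potential.
\end{lemma}

\begin{proof}
Map an $O(1)$-neighbourhood of the geodesic sides to a tree $T$ with at most $n+2$ leaves, changing distances by $O(1)$. Bodies become oriented segments of $T$, subdivided into blocks. Call a block a \emph{$t$-block} if its type is $b_{t,i}$ for some $i$.

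There are at most $n$ branch points and $(n+2)^2$ sides. On each side, at most four blocks of bodies come within $L$ of a given point. By the choice of $N$, there is an index $t$ such that no $t$-block comes within $L$ of a branch point.

Let $\beta$ be a $t$-block. Its $L$-neighbourhood in $T$ is an arc. Suppose that another block $\beta'$ contains a point of $\beta$ that is not close to an end of $\beta$. Then the two have a long overlap, so by $(*)$ they have the same type and direction. They even coincide up to $O(1)$, since otherwise a block adjacent to $\beta'$, which has a different type, would have a long overlap with $\beta$.

So the $t$-blocks fall into classes of blocks that coincide up to $O(1)$. For each class, mark the midpoint of one member. If its type is $b_{t,i}$, crossing the mark reads $q_i$ in the direction of the block and $q_i^{-1}$ in the other direction. A body of type $i$ crosses exactly one mark, and reads $q_i$. Every junction is at distance at least $L/2-O(1)$ from every mark, so no mark separates the ends of an edge labelled $1$. The product read along $T$ from a fixed root is therefore a potential.
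\end{proof}

For a component of $\Gamma(\sigma)$ with vertex set $V$, let $E$ be the quotient of $V\times Q$ by the relations $(w',a)\sim(w,qa)$, one family for each edge from $w$ to $w'$ labelled $q$. A potential gives a bijection $E\to Q$, $(w,a)\mapsto\ell(w)a$, which is canonical up to a left translation. We write $w$ also for the class of $(w,1)$. Put
\[C_j(\sigma)=\bigoplus_E\R[E^{j+1}],\]
with the simplicial boundary and the $\ell^1$-norm. For a face $\tau$ of $\sigma$, there are canonical and compatible chain maps of norm at most one
\[C_*(\tau)\longrightarrow C_*(\sigma)\longrightarrow C_*(Q):=\R[Q\backslash Q^{*+1}].\]
A cycle $z\in C_j(\sigma)$ with $j\geq1$ has a canonical filling $\operatorname{cone}(z)$ of norm at most $\|z\|$. It is defined in each summand by averaging the cones over all the points that appear in $z$.

\subsection{A random threshold}

Let $\theta$ be uniformly distributed in $[\theta_0,2\theta_0]$. An occurrence is \emph{active} if its score is less than $\theta$. A \emph{run} on $(x,y)$ is a maximal sequence of active occurrences in which the terminal junction of each is close to the initial junction of the next. By Lemma \ref{separation}, the runs partition the active occurrences, and each run has a direction. Its sign is $+$ if it is forward and $-$ if it is backward.

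A run of $m$ occurrences on $(gx_*,hx_*)$ determines points $o_0,\dots,o_m$ in one of the sets $E$, since close junctions are identified there. Define
\[\Phi^\theta_1(g,h)=\sum_{\text{runs}}\pm\Big((o_0,o_m)-\sum_{j=1}^m(o_{j-1},o_j)\Big)\in C_1(g,h).\]
This is a cycle. Put $\Phi^\theta_0=0$ and, for $2\leq k\leq n+1$,
\[\Phi^\theta_k(\sigma)=\operatorname{cone}\big(\Phi^\theta_{k-1}(\partial\sigma)\big)\in C_k(\sigma).\]
The images in $C_*(Q)$ form a $G$-invariant chain map in degrees at most $n+1$. For fixed $\sigma$ they are step functions of $\theta$. Let $\Phi_k(\sigma)\in C_k(Q)$ be their expectation.

\begin{proposition}\label{bounded}
For $2\leq k\leq n+1$, we have $\sup_\sigma\mathbb E\|\Phi^\theta_k(\sigma)\|<\infty$.
\end{proposition}

\begin{proof}
Coning does not increase norms, so it suffices to bound $\mathbb E\|\Phi^\theta_1(\partial\sigma)\|$ for $\sigma\in G^3$. Let $x,y,z$ be the corresponding points of $X$. The constants in this proof may depend on $L$.

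Two active occurrences on different sides are \emph{matched} if they share a marker. That marker lies along the common leg of the two sides, so it cannot lie on the third side. By Lemma \ref{separation}, each occurrence is matched with at most one other. Matched occurrences give the same element of $C_1(\sigma)$, and they carry opposite signs in $\partial\sigma$. Let $U$ be the number of active occurrences that are not matched.

We first bound $\mathbb E U$. Consider an occurrence on $(x,y)$ that lies on the leg of $x$, at distance $j$ from the centre of the triangle. For a junction $o$ of any of its markers,
\[(y|z)_o\geq(y|z)_x-d(x,o)\geq j-O(1).\]
By \eqref{visual} and the triangle inequality, replacing $y$ by $z$ changes the score of each of these markers by at most $Ce^{-\varepsilon j}$. Let $s$ be the score of the occurrence. If $\theta>s+Ce^{-\varepsilon j}$, it is matched with an occurrence on $(x,z)$. If $\theta\leq s$, it is not active. So it contributes to $U$ with probability at most $Ce^{-\varepsilon j}/\theta_0$.

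The same estimate holds for each leg of each side. Along a side, the occurrences are spaced at least $L$ apart, and boundedly many come close to the centre. Summing a geometric series bounds $\mathbb EU$ independently of $\sigma$.

It remains to bound the norm in terms of $U$. Of the terms $(o_{j-1},o_j)$, at most $U$ fail to cancel. Call a run \emph{good} if all its occurrences are matched with occurrences of one and the same side. Along a side, the side of the matching partner changes at most once. So at most $U+3$ runs are not good, and they contain at most $2U+6$ maximal strings of consecutive occurrences matched with a single side.

A good run is matched into a single run of another side. If that run is also good, the two are matched entirely and their terms $(o_0,o_m)$ cancel. Otherwise the good run is matched with one of the strings just counted. Altogether $\|\Phi^\theta_1(\partial\sigma)\|\leq4U+9$.
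\end{proof}

Since $n-1\geq2$, the chain map $\Phi$ induces a bounded linear map
\[\Phi^*\colon\Hb^n(Q)\to\Hb^n(G).\]

\subsection{Positive words}

Let $M$ be the free semigroup on $d$ letters. Let $\iota\colon M\to G$ and $\pi\colon M\to Q$ send the $i$-th letter to $g_i$ and to $q_i$ respectively. The bounded cohomology of $M$ is that of the bar complex $\ell^\infty(M^k)$.

\begin{lemma}\label{positive}
The maps $\iota^*\Phi^*$ and $\pi^*$ from $\Hb^n(Q)$ to $\Hb^n(M)$ are equal.
\end{lemma}

\begin{proof}
Write simplices of $M$ as tuples $\sigma=(m_0,\dots,m_k)$ of possibly empty words, each a proper prefix of the next, up to left multiplication.

A side of $\iota\sigma$ stays close to the path spelled by the corresponding subword. By the argument of Lemma \ref{separation}, every marker lying on it is forward, and its body follows one letter of that subword, of the same type. This letter is neither the first nor the last, because the side must extend beyond the junctions. Conversely, every other letter gives a marker of score at most $e^{-\varepsilon L+O(1)}<\theta_0$. Hence, for every $\theta$, the side carries just one run, formed by the inner letters of the subword (or no run, if there are no inner letters).

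Each vertex of $\Gamma(\iota\sigma)$ is close to $\iota(m)x_*$ for a unique prefix $m$ of $m_k$. Assigning $\pi(m)$ to that vertex gives potentials that are compatible with faces. They lift $\Phi\iota$ to an equivariant chain map $\widetilde\Phi$ with values in $\R[Q^{*+1}]$.

Define another equivariant chain map $\Psi$ as follows. Put $\Psi_0=0$, and $\Psi_k(\sigma)=(\pi m_0,\dots,\pi m_k)$ for $k\geq2$. Put
\[\Psi_1(m_0,m_1)=(\pi m_0,\pi m_1)-\sum_j(\pi w_{j-1},\pi w_j),\]
where $w_j$ runs through the successive prefixes from $m_0$ to $m_1$. This is a chain map because the sums over $j$ cancel on the boundary of a $2$-simplex.

The difference $D=\Psi-\widetilde\Phi$ is bounded in each degree up to $n+1$. Indeed $D_0=0$, the description of the runs gives $\|D_1\|\leq4$, and Proposition \ref{bounded} covers the other degrees. Put $h_0=0$, and let $h_k(\sigma)$ be the cone with apex $\pi m_0$ over the cycle $D_k(\sigma)-h_{k-1}(\partial\sigma)$. This is a bounded equivariant chain homotopy from $\widetilde\Phi$ to $\Psi$, and $\Psi_n$ induces $\pi^*$.
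\end{proof}

\subsection{Means on the free semigroup}

A \emph{mean} on $M$ is a positive unital functional on $\ell^\infty(M)$, which we write as an integral. The convolution
\[(\alpha\beta)(F)=\int\Big(\int F(xy)\,d\beta(y)\Big)d\alpha(x)\]
is associative, affine in both variables, and weak-$*$ continuous in $\alpha$. The next lemma is an application of the minimal left ideal argument from the theory of compact semigroups \cite{El}, and we claim no originality for it.

\begin{lemma}\label{means}
There are means $\nu_q$ concentrated on $\pi^{-1}(q)$, for $q\in Q$, such that $\nu_q\nu_{q'}=\nu_{qq'}$.
\end{lemma}

\begin{proof}
Let $P_q$ be the set of means concentrated on $\pi^{-1}(q)$. It is non-empty, compact and convex, and $P_qP_{q'}\subseteq P_{qq'}$. By Zorn's lemma, $P_1$ has a minimal non-empty closed convex left ideal $I$. Fix $e\in I$.

The set $\{\alpha\in I:\alpha e=\alpha\}$ is a closed convex left ideal. It is non-empty by the Markov--Kakutani theorem, so it equals $I$. In particular $e^2=e$. This holds for every element of $I$ in place of $e$, so $\alpha\beta=\alpha$ for all $\alpha,\beta\in I$. For $\gamma\in P_1$ we have $\gamma e\in I$, and therefore $e\gamma e=e$.

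Now let $\alpha,\beta\in eP_qe$ and $\gamma\in eP_{q^{-1}}e$. Then $\alpha\gamma=\gamma\beta=e$, so $\alpha=\alpha\gamma\beta=\beta$. Thus $eP_qe$ consists of a single mean $\nu_q$, and these means multiply as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Define $R\colon\ell^\infty(M^k)\to\ell^\infty(Q^k)$ by
\[(RF)(a_1,\dots,a_k)=\int\cdots\int F(x_1,\dots,x_k)\,d\nu_{a_k}(x_k)\cdots d\nu_{a_1}(x_1),\]
integrating in $x_k$ first. This map has norm one, and $R\pi^*$ is the identity. It commutes with the two outer face maps because means are unital, and with the inner ones because $\nu_a\nu_{a'}=\nu_{aa'}$. So it descends to bounded cohomology. By Lemma \ref{positive}, $R\iota^*\Phi^*=R\pi^*$ is the identity of $\Hb^n(Q)$.
\end{proof}

\section{Unboundedness of characteristic classes}\label{s:classes}

\begin{proof}[Proof of Corollary \ref{C}]
By Theorem \ref{B}, every bounded class on a diffeomorphism group is the restriction of a bounded class on the homeomorphism group. So we may take $r=0$. By Thurston's theorem \cite{Th,McD}, the cohomology of $\Homeo_+(S)$ or $\Homeo_\circ(S)$ is that of the classifying space of the topological group. The identity component is contractible in genus at least two, and has the homotopy type of $T^2$ for the torus and of $\mathrm{SO}(3)$ for the sphere \cite{Ham}. This proves both statements in genus at least two.

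For the torus, the cohomology is $\mathrm{Sym}^k(\R^2)$ in degree $2k$ and vanishes in odd degrees. Conjugation by linear maps induces the standard action of $\mathrm{SL}_2(\Z)$. On the subspace of bounded classes, the Gromov seminorm is an invariant norm, so bounded classes have bounded orbits. A vector with bounded orbit is fixed by all unipotent elements. For $k\geq1$ it is therefore zero.

For the sphere, the cohomology is $\R[p_1]$. The class $p_1^k$ restricts to the $2k$-th power of the Euler class on the point stabilizer $\Homeo_+(\R^2)$. That power is non-zero \cite{McD}, while $\Homeo_+(\R^2)$ is boundedly acyclic \cite{FMN}. Hence $p_1^k$ is unbounded for $k\geq1$, as was shown in \cite[\S5]{FMN}.
\end{proof}

\section{Further results and questions}\label{s:further}

\subsection{Results}

\begin{corollary}
Let $S$ have positive genus and let $\Diff^\infty_\circ(S)\leq H\leq\Homeo_\circ(S)$. Then $\rHb^n(H)$ is infinite-dimensional for all $n\geq2$.
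\end{corollary}

\begin{proof}
The isomorphism of Theorem \ref{regularity} factors through $\Hb^n(H)$. Now apply Theorem \ref{A}.
\end{proof}

This covers, for example, the bi-Lipschitz and the quasiconformal homeomorphisms that are isotopic to the identity.

\begin{corollary}
Let $\phi,\phi'\colon\Gamma\to\Diff^r_+(S)$ be homomorphisms that are conjugate in $\Homeo_+(S)$. Then they induce the same map in bounded cohomology.
\end{corollary}

\begin{proof}
By Theorem \ref{B}, every class extends to $\Homeo_+(S)$, where conjugation acts trivially on bounded cohomology.
\end{proof}

Theorem \ref{criterion} also applies to free groups, and more generally to acylindrically hyperbolic groups. We make no claim of novelty for that case, where classes can already be extended by \cite{FPS}.

\subsection{Questions}

The sphere is the one closed oriented surface left out of Theorem \ref{A}. Its groups have vanishing $\Hb^2$ and $\Hb^3$ \cite{MN}, so they fail the Bestvina--Fujiwara condition. By Section \ref{s:surfaces}, the question of \cite{FMN} for $S^2$ is equivalent, in every regularity, to the following question about planar curve diagrams.

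\begin{question}
Is the countable semisimplicial set $\Homeo_+(S^2)\backslash K^0_\bullet$ boundedly acyclic?
\end{question}

Our retractions are only linear, and we have not studied products.

\begin{question}
What is the ring structure of $\Hb^*(\Homeo_\circ(S))$ in positive genus?
\end{question}

\begin{thebibliography}{BHW}
\footnotesize

\bibitem[BF]{BF} M. Bestvina and K. Fujiwara, \emph{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. 6 (2002).

\bibitem[BHW]{BHW} J. Bowden, S. Hensel and R. Webb, \emph{Quasi-morphisms on surface diffeomorphism groups}, J. Amer. Math. Soc. 35 (2022).

\bibitem[Br]{Br} M. Brandenbursky, \emph{Bounded cohomology of transformation groups in all degrees}, arXiv:2610.11327.

\bibitem[BM]{BM} M. Brandenbursky and M. Marcinkowski, \emph{Bounded cohomology of transformation groups}, Math. Ann. 382 (2022).

\bibitem[El]{El} R. Ellis, \emph{Lectures on topological dynamics}, Benjamin, 1969.

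\bibitem[FMN]{FMN} F. Fournier-Facio, N. Monod and S. Nariman, \emph{The bounded cohomology of transformation groups of Euclidean spaces and discs}, with an appendix by A. Kupers, arXiv:2405.20395.

\bibitem[FPS]{FPS} R. Frigerio, M. B. Pozzetti and A. Sisto, \emph{Extending higher-dimensional quasi-cocycles}, J. Topol. 8 (2015).

\bibitem[GH]{GH} \'E. Ghys and P. de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.

\bibitem[Gr]{Gr} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem[Ham]{Ham} M.-E. Hamstrom, \emph{Homotopy in homeomorphism spaces, TOP and PL}, Bull. Amer. Math. Soc. 80 (1974).

\bibitem[Hat]{Hat} A. Hatcher, \emph{The Kirby torus trick for surfaces}, arXiv:1312.3518.

\bibitem[Hi]{Hi} M. Hirsch, \emph{Differential topology}, Springer, 1976.

\bibitem[HO]{HO} M. Hull and D. Osin, \emph{Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. 13 (2013).

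\bibitem[HW]{HW} W. Hurewicz and H. Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

\bibitem[KS]{KS} R. Kirby and L. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton University Press, 1977.

\bibitem[MM]{MM} S. Matsumoto and S. Morita, \emph{Bounded cohomology of certain groups of homeomorphisms}, Proc. Amer. Math. Soc. 94 (1985).

\bibitem[McD]{McD} D. McDuff, \emph{The homology of some groups of diffeomorphisms}, Comment. Math. Helv. 55 (1980).

\bibitem[Mi]{Mi} I. Mineyev, \emph{Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001).

\bibitem[MN]{MN} N. Monod and S. Nariman, \emph{Bounded and unbounded cohomology of homeomorphism and diffeomorphism groups}, Invent. Math. 232 (2023).

\bibitem[Th]{Th} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974).

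\bibitem[V\"a]{Va} J. V\"ais\"al\"a, \emph{Gromov hyperbolic spaces}, Expo. Math. 23 (2005).

\bibitem[Zh]{Zh} Z. Zhou, \emph{Bounded cohomology of diffeomorphism groups of higher dimensional spheres}, arXiv:2411.14059.

\end{thebibliography}

\end{document}
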